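\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{rhp}{Riemann--Hilbert problem}[section]
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sfa}{{\sf a}}
\newcommand{\sfb}{{\sf b}}
\newcommand{\sfc}{{\sf c}}
\newcommand{\sfr}{{\sf r}}
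\newcommand{\sfE}{{\sf E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathrm{f}}
\newcommand{\sw}{\mathrm{s}}
\newcommand{\sol}{\mathrm{sol}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\vel}{vel}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Soliton resolution on a torus]{Soliton resolution on a torus: the Landau--Lifshitz equation without spectral assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Schwartz class solution of the fully anisotropic Landau--Lifshitz equation approaches an explicit reflectionless solution, uniformly on the line, as $t\to\infty$. The eigenvalues may be multiple or infinite in number, and arbitrary spectral singularities are allowed. Along almost every ray we also compute the radiation with an error $\cO(t^{-3/2})$.
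\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The inverse scattering method suggests that a localized solution of an integrable dispersive equation eventually splits into solitons and decaying radiation. The nonlinear steepest descent method of Deift and Zhou \cite{DZ93} makes this rigorous when the spectrum of the Lax operator is simple enough. For the focusing nonlinear Schr\"odinger (NLS) equation, Borghese, Jenkins and McLaughlin \cite{BJM} proved soliton resolution for data with finitely many simple eigenvalues and no spectral singularities. These conditions can fail in the Schwartz class: Zhou \cite{Zhou} constructed potentials whose eigenvalues accumulate on the real axis. Special cases were analyzed by Kamvissis \cite{Kam95,Kam96}, and the large time behavior of non-generic solutions is Problem 8 in Deift's list \cite{Deift}. In this paper we answer the corresponding question, in the uniform norm, for the fully anisotropic Landau--Lifshitz (LL) equation.

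The Lax pair of the LL equation, due to Sklyanin \cite{Skl} and to Borovik and Robuk \cite{BR}, has its spectral parameter on a torus. Mikhailov \cite{Mik} and Rodin \cite{Rod} developed the associated Riemann--Hilbert problem, and multi-soliton solutions were obtained by dressing; see \cite{BBI} for the history. Bikbaev and Its \cite{BI} found the leading term of the large time asymptotics in the absence of solitons. Desiraju, Its and Prokhorov \cite{DIP} proved this formula by carrying the steepest descent method over to the torus. Their theorem is our starting point. It assumes that the transition coefficient has no zeros, it holds in a sector $0<m\le x/t\le M$, and its error term is $\cO(t^{-2/3})$. Other asymptotic results for models of this type concern the isotropic equation \cite{ZGX} or perturbations of solitons and domain walls \cite{Bah,IMS,LWZ}.

The equation is
\begin{equation}\label{LL}
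\partial_tL=L\times\partial_x^2L+L\times JL,\qquad |L|=1,\qquad J=\diag(J_1,J_2,J_3),\quad J_1<J_2<J_3 .
\end{equation}
It is the compatibility condition of $\partial_x\Psi=U\Psi$, $\partial_t\Psi=V\Psi$, where
\begin{equation}\label{Lax}
U=-\ii\sum_{j=1}^3L_jw_j\sigma_j,\qquad
V=\ii\sum_{j=1}^3\Big(2L_j\frac{w_1w_2w_3}{w_j}+(\partial_xL\times L)_jw_j\Big)\sigma_j .
\end{equation}
Here $\sigma_j$ are the Pauli matrices and
\[
(w_1,w_2,w_3)=\frac{\rho}{\mathrm{sn}(\lambda,k)}\big(1,\mathrm{dn}(\lambda,k),\mathrm{cn}(\lambda,k)\big),\qquad
\rho=\frac{\sqrt{J_3-J_1}}2,\qquad k^2=\frac{J_2-J_1}{J_3-J_1}.
\]
We call a smooth solution on $\R\times[0,\infty)$ a \emph{Schwartz solution} if $L_1,L_2,\partial_xL\in\mathcal S(\R)$, locally uniformly in $t$, and $L\to(0,0,1)$ as $x\to-\infty$. Then $L\to(0,0,\epsilon)$ as $x\to+\infty$, with $\epsilon=\pm1$. We allow both signs; \cite{DIP} treats $\epsilon=1$. Every initial condition with these properties generates a Schwartz solution (Appendix \ref{app:proofs}).

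We need some notation. With $K,K'$ the complete elliptic integrals, put
\[
\Omega=\{0<\Im\lambda<2K'\},\qquad \Lambda=2K\Z+2\ii K'\Z,\qquad \lambda^*=\bar\lambda+2\ii K',
\]
\[
\varkappa=\frac xt,\qquad p(\lambda)=\varkappa w_3-2w_1w_2,\qquad \vel(\lambda)=\frac{2\Im(w_1w_2)}{\Im w_3}.
\]
The \emph{middle line} is $\Im\lambda=K'$. The velocity $\vel$ extends continuously to $\overline\Omega\setminus\Lambda$ and decreases from $+\infty$ to $-\infty$ on $(-2K,0)$. The point $\lambda_0(\varkappa)$ of this interval at which $\vel=\varkappa$ is the stationary point of $p$.

The scattering data are described in section \ref{sec:direct}. They consist of the transition coefficient $\sfa$, which is bounded and analytic in $\Omega$, the reflection coefficient $\sfr$, and a norming germ $\sfc_\mu$ for each point $\mu$ of the zero set $Z\subset\Omega$ of $\sfa$. The real zeros of $\sfa$ are the \emph{spectral singularities}. One has
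\begin{equation}\label{factor}
\sfa=B\,d,\qquad d(\lambda)=\exp\Big\{\frac{\ii}{\rho}\int_{-2K}^0w_3(\eta-\lambda)\,\dd\fm(\eta)\Big\},
\end{equation}
where $B$ is a Blaschke product and $\fm$ is a positive measure. Away from the spectral singularities $\fm$ has the density
\[
\nu(\eta)=\frac1{2\pi}\log\big(1+|\sfr(\eta)|^2\big).
\]
For $\eta\in[-2K,0]$ we write $d=d^{\fa}_\eta d^{\sw}_\eta$. The \emph{fast} factor $d^{\fa}_\eta$ comes from the integral over $[-2K,\eta]$ and the \emph{slow} factor $d^{\sw}_\eta$ from $[\eta,0]$. A point mass at $\eta$ is shared equally. The modified norming germs are
\begin{equation}\label{cplus}
\sfc^+_\mu=\sfc_\mu\,d^{\sw}_\eta/d^{\fa}_\eta,\qquad \eta=\lambda_0(\vel(\mu)).
\end{equation}
In section \ref{sec:inverse} we construct the reflectionless solution $L^{\sol}$ of \eqref{LL} with eigenvalues $Z$ and norming germs $\sfc^+_\mu$. It is a multi-soliton if $Z$ is finite modulo $2K$. Otherwise it is a limit of multi-solitons, uniformly in $(x,t)\in\R^2$.

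\begin{theorem}\label{thm1}
For every Schwartz solution of \eqref{LL},
\[
\lim_{t\to+\infty}\ \sup_{x\in\R}\big|L(x,t)-L^{\sol}(x,t)\big|=0 .
\]
In particular, if $Z$ is empty, then $L\to(0,0,1)$ uniformly, whatever the spectral singularities are.
\end{theorem}

Our second result describes the radiation. The set
\[
\mathcal V=\{\vel(\mu):\ \mu\in\overline\Omega,\ \sfa(\mu)=0\}
\]
is compact and has measure zero. For $\varkappa\notin\mathcal V$, let $B^{\sw}$ be the Blaschke product over the zeros with $\vel<\varkappa$, taken real on the middle line. Let $n$ be the number of its zeros on that line, modulo $2K$ and with multiplicity. We use a corrected stationary point: $\lambda_1$ is the critical point of $p+\frac{\log t}{2t}\nu$ close to $\lambda_0(\varkappa)$. Put
\[
\varphi=-\partial_\lambda^2\Big(p+\frac{\log t}{2t}\nu\Big)(\lambda_1),\qquad \nu_1=\nu(\lambda_1),\qquad
A=\frac1\rho\Big(\frac{2\nu_1}{t\varphi}\Big)^{1/2},
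\]
\begin{equation}\label{theta}
\begin{gathered}
\theta=2tp(\lambda_1)+\nu_1\log(2\varphi t)-\frac\pi4-\arg\Gamma(\ii\nu_1)+\arg\sfr(\lambda_1)+2\gamma,\\
\gamma=\lim_{\lambda\uparrow\lambda_1}\Big(\arg\big(B^{\sw}d^{\sw}_{\lambda_1}\big)(\lambda)+\nu_1\log(\lambda_1-\lambda)\Big).
\end{gathered}
\end{equation}

\begin{theorem}\label{thm2}
Let $L$ be a Schwartz solution and let $I$ be a closed interval, bounded or not, that is disjoint from $\mathcal V$. As $t\to+\infty$, uniformly for $x/t\in I$,
\begin{align*}
L_1&=-A\,w_2(\lambda_1)\cos\theta+\cO(t^{-3/2}),\\
L_2&=-(-1)^nA\,w_1(\lambda_1)\sin\theta+\cO(t^{-3/2}),\\
L_3&=(-1)^n\big(1-\tfrac12(L_1^2+L_2^2)\big)+\cO(t^{-2}).
\end{align*}
\end{theorem}

Under the hypothesis of \cite{DIP} the set $\mathcal V$ is empty, so one may take $I=\R$. We can also give the exact accuracy of the uncorrected formula of \cite{BI,DIP}. Its order is familiar from the higher order expansions of \cite{DZ94}.

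\begin{corollary}\label{cor}
Let $I$ be compact, and replace $\lambda_1$ and $\varphi$ in Theorem \ref{thm2} by $\lambda_0$ and $\varphi_0=-\partial_\lambda^2p(\lambda_0)$. Then the error in $(L_1,L_2)$ is $\cO(t^{-3/2}\log^2t)$. It has exactly this order on every ray with $\nu'(\lambda_0)\ne0$.
\end{corollary}

When there are no spectral singularities, one formula covers the whole line, including the solitons. It involves the matrix $S$ that solves Riemann--Hilbert problem \ref{rhpS}.

\begin{theorem}\label{thm3}
Let $L$ be a Schwartz solution such that $\sfa$ has no real zeros. Define $\theta$ by \eqref{theta} with $B^{\sw}=1$, put $Y=S\diag(1/B,1)$, and define $\mathbf w\in\R^3$ by
\[
\mathbf w_j=w_j(\lambda_1)\,\mathbf n_j,\qquad
\sum_{j=1}^3\mathbf n_j\sigma_j=Y(\lambda_1)(\sigma_1\sin\theta-\sigma_2\cos\theta)Y(\lambda_1)^{-1}.
\]
As $t\to+\infty$, uniformly for $x\in\R$,
\[
L=L^{\sol}+A\,\mathbf w\times L^{\sol}+\cO(t^{-1}\log t).
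\]
\end{theorem}

\begin{remark}
We obtain no rate in Theorem \ref{thm1} on the rays that carry spectral singularities. We also do not prove that the errors in Theorems \ref{thm2} and \ref{thm3} are optimal.
\end{remark}

\begin{remark}
The overall sign of $L_1,L_2$ in Theorem \ref{thm2} is opposite to the one printed in the arXiv version of \cite{DIP}; this amounts to $\sfr\to-\sfr$. Our sign can be checked on small data. In the normalization of section \ref{sec:direct} one has, to first order,
\[
\sfr\,\ee^{-4\ii tw_1w_2}=\ii\int_\R(w_1L_1+\ii w_2L_2)\ee^{-2\ii w_3x}\dd x,
\]
and stationary phase shows that Theorem \ref{thm2} is consistent with this identity.
\end{remark}

The proofs start from the fact that the Jost vectors have norm one on $\partial\Omega$. They are therefore bounded by one in $\Omega$ for all $x$ and $t$, and form a normal family. We prove Theorem \ref{thm1} by identifying the limit points. A subharmonicity argument shows that, in the limit, one Jost vector is divisible by the fast part of $\sfa$ and the other by the slow part. The main obstacle is a point mass of $\fm$ at the stationary point. We show that it is governed by the Riemann--Hilbert problem for the rogue wave of infinite order of Bilman, Ling and Miller \cite{BLM}, and that this problem becomes diagonal for large time. In Theorems \ref{thm2} and \ref{thm3}, the same a priori bound replaces the solvability theory of singular integral equations on the torus. There we use the $\db$ version of steepest descent \cite{MM,DMM}, the parabolic cylinder model of Its \cite{Its}, and Sklyanin's classical $r$-matrix as a Cauchy kernel, as in \cite{RS}.

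Section \ref{sec:direct} treats direct scattering and section \ref{sec:inverse} constructs $L^{\sol}$. Section \ref{sec:model} studies the model problem for a point mass, and section \ref{sec:proof1} proves Theorem \ref{thm1}. The steepest descent analysis is in section \ref{sec:NSD}, and the remaining results are derived in section \ref{sec:proof2}. The appendices contain the facts we need on elliptic and parabolic cylinder functions, and two technical proofs.

\section{Direct scattering problem}\label{sec:direct}

We write $\mathbf L=\sum L_j\sigma_j$ and $\sfE=\ee^{2\ii tp}$, where $tp=xw_3-2tw_1w_2$. Since $\Im w_3<0$ in $\Omega$,
\begin{equation}\label{modE}
|\sfE(\lambda)|=\exp\big\{2|\Im w_3(\lambda)|\,(x-t\vel(\lambda))\big\}.
\end{equation}
The Jost vectors are the solutions of
\[
\partial_xu=(U+\ii w_3)u,\qquad \partial_xv=(U-\ii w_3)v
\]
with the following limits. As $x\to-\infty$, $v\to(0,1)^T$. As $x\to+\infty$, $u\to(1,0)^T$ if $\epsilon=1$, and $u\to(0,\ii)^T$ if $\epsilon=-1$. For $\epsilon=1$ these are the vectors $\upsilon_+^{(1)}$, $\upsilon_-^{(2)}$ of \cite{DIP}. Put
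\[
M=(u,v),\qquad \sfa=\det M,\qquad\text{and, for real $\lambda$,}\quad \sfb=\sfE^{-1}v^\dagger u,\quad \sfr=\sfb/\sfa .
\]
Let $\Phi(\lambda,x,t)$ be the solution of the Lax pair with $\Phi(\lambda,0,0)=\one$. It is analytic in $\C\setminus\Lambda$ and unitary for real $\lambda$. A subscript $0$ on $M$, $u$, $v$ means $x=t=0$. Near the real axis we also use the coordinate $z=-w_3(\lambda)$ of Appendix \ref{app:ell}.

The next proposition goes back to \cite{Skl,Rod,DIP}, apart from the case $\epsilon=-1$ and the uniformity in (3). It is proved in Appendix \ref{app:proofs}.

\begin{proposition}\label{prop:jost}
\begin{enumerate}
\item $M$ is analytic in $\Omega$, continuous in $\overline\Omega$ and smooth in $\overline\Omega\setminus\Lambda$. On $\partial\Omega$ we have $|u|=|v|=1$, and so $|u|,|v|,|\sfa|\le1$ in $\Omega$.
\item With $\Sigma=\diag(\epsilon,-1)$,
\begin{equation}\label{sym}
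M(\lambda+2K)=\sigma_3M(\lambda)\Sigma,\qquad M(\lambda^*)=\sigma_3\overline{M(\lambda)}\sigma_3 .
\end{equation}
\item $M(0)$ is unitary and $M(0)\sigma_3M(0)^{-1}=\mathbf L$. Uniformly in $x$ and $t$,
\begin{equation}\label{wkb}
M(\ii y)\sigma_3M(\ii y)^{-1}=\mathbf L+\cO(y^{1/2}),\qquad y\downarrow0 .
\end{equation}
\item $M\ee^{-\ii tp\sigma_3}=\Phi M_0$. In particular $\sfa$ and $\sfb$ do not depend on $(x,t)$.
\item $\sfb$ is a Schwartz function of $z\in\R$. The $z$-derivatives of $\sfa$ are bounded in a strip $0\le\Im z\le\delta$.
\end{enumerate}
\end{proposition}

By (2) and (3), $\sfa$ has no zeros near $\Lambda$. For real $\lambda$ put $h^\perp=(\bar h_2,-\bar h_1)^T$. Then
\begin{equation}\label{realrel}
u=\sfa\,v^\perp+\sfb\,\sfE\,v,\qquad v=-\sfa\,u^\perp+\bar\sfb\,\sfE^{-1}u,\qquad |\sfa|^2+|\sfb|^2=1 .
\end{equation}
These relations have local analytic versions, which remain valid at spectral singularities.

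\begin{proposition}\label{prop:local}
Let $\mu\in\overline\Omega\setminus\Lambda$. In a neighborhood $D$ of $\mu$ in $\overline\Omega$,
\begin{equation}\label{local}
u=\sfa\,\psi+\sfc\,\sfE\,v ,
\end{equation}
where $\psi$ and $\sfc$ are continuous in $D$ and analytic in its interior. The function $\sfc$ does not depend on $(x,t)$, and $\sfc(\mu)\ne0$ if $\sfa(\mu)=0$. If $\mu$ is real, then $|\psi|$ does not depend on $(x,t)$ on $D\cap\R$, and $|\psi(\mu)|=1$. The same holds with $(u,v,\sfE)$ replaced by $(v,u,\sfE^{-1})$.
\end{proposition}

\begin{proof}
The vectors $u_0(\mu)$ and $v_0(\mu)$ are nonzero, because they are values of nontrivial solutions of linear equations. Choose a constant vector $h$ with $\det(h,v_0(\mu))=1$, taking $h=v_0(\mu)^\perp$ if $\mu$ is real. Put $\psi_0=h/\det(h,v_0)$ and $\sfc=\det(\psi_0,u_0)$. Then $u_0=\sfa\psi_0+\sfc v_0$. Applying $\ee^{\ii tp}\Phi$ gives \eqref{local} with $\psi=\ee^{\ii tp}\Phi\psi_0$. The matrix $\ee^{\ii tp}\Phi$ is unitary on the real axis, and the other claims follow.
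\end{proof}

Let $\mu\in Z$ have multiplicity $n_\mu$. We write $f\equiv g$ at $\mu$ if $f-g=\cO((\lambda-\mu)^{n_\mu})$. The \emph{norming germ} $\sfc_\mu$ is the function $\sfc$ of \eqref{local}, so that
\begin{equation}\label{cong}
u\equiv\sfc_\mu\sfE\,v\quad\text{at }\mu .
\end{equation}
By \eqref{sym}, $\sfa(\lambda+2K)=\epsilon\sfa(\lambda)$ and $\sfa(\lambda^*)=\overline{\sfa(\lambda)}$, and
\begin{equation}\label{symc}
\sfc_{\mu+2K}(\lambda+2K)\equiv-\epsilon\,\sfc_\mu(\lambda),\qquad
\overline{\sfc_{\mu^*}(\lambda^*)}\equiv-\sfc_\mu(\lambda)\quad\text{at }\mu .
\end{equation}

We now derive \eqref{factor}. The strip $\Omega$ is conformally a disc, so $\sfa=Bd$, where $B$ is a Blaschke product and $d$ has no zeros and satisfies $|d|\le1$. We fix the constant in $B$ so that $d>0$ on the middle line. Then $d$ is $2K$-periodic and $B(\lambda+2K)=\epsilon B(\lambda)$.

The function $-\log|d|$ is nonnegative and harmonic on the annulus $\Omega/2K\Z$, and it is invariant under $\lambda\mapsto\lambda^*$. Up to a constant factor, $\Im w_3(\eta-\lambda)$ is the sum of the Poisson kernels of the annulus at $\eta$ and $\eta^*$. The Herglotz representation therefore gives \eqref{factor}. The absolutely continuous part of $\fm$ has density $-\pi^{-1}\log|\sfa|=\nu$. Its singular part is carried by the real zeros of $\sfa$, since $\sfa$ is continuous.

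The factors $d^{\fa}_\eta$, $d^{\sw}_\eta$ are periodic and positive on the middle line, and $\vel(\mu^*)=\vel(\mu+2K)=\vel(\mu)$. Hence the germs $\sfc^+_\mu$ also satisfy \eqref{symc}.

\section{Inverse scattering problem in the reflectionless case}\label{sec:inverse}

A bounded analytic matrix function in $\Omega$ is \emph{inner} if its boundary values are unitary almost everywhere. An inner function is contractive.

\begin{rhp}\label{rhpS}
For $(x,t)\in\R^2$, find a $2\times2$ matrix function $S=(S^{(1)},S^{(2)})$ such that:
\begin{enumerate}
\item $S$ is inner in $\Omega$ and $\det S=B$;
\item $S^{(1)}\equiv\sfc^+_\mu\sfE\,S^{(2)}$ at every $\mu\in Z$;
\item $S$ has the symmetries \eqref{sym}.
\end{enumerate}
\end{rhp}

\begin{proposition}\label{prop:rigid}
\begin{enumerate}
\item Let $F$ be analytic and contractive in $\Omega$, with $\det F=1$ and
\begin{equation}\label{symF}
F(\lambda+2K)=\sigma_3F(\lambda)\sigma_3,\qquad F(\lambda^*)=\sigma_3\overline{F(\lambda)}\sigma_3 .
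\end{equation}
Then $F=\pm\one$.
\item Let $S_1,S_2$ be analytic in $\Omega$, with columns of norm at most one, determinant $B$ and the symmetries \eqref{sym}. If $S_1\adj S_2\equiv0$ at every $\mu\in Z$, then $S_1=\pm S_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
A contraction of determinant one is unitary, and an analytic function with unitary values is constant. By \eqref{symF} this constant is diagonal and real, which proves (1). In (2), both matrices are inner by the equality case of Hadamard's inequality. So $F=S_1\adj S_2/B$ is bounded with unitary boundary values, and (1) applies.
\end{proof}

We note for later use that the entries of $S_1\adj S_2$ are $\pm(fg'-gf')$, where $(f,g)$ is a row of $S_1$ and $(f',g')$ is a row of $S_2$.

\begin{proposition}\label{prop:exist}
Riemann--Hilbert problem \ref{rhpS} has a solution, and it is unique up to sign.
\end{proposition}

\begin{proof}
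Uniqueness follows from Proposition \ref{prop:rigid}(2). For existence, let $H^2$ be the conformally invariant Hardy space of $\Omega$. Let $\cK$ be the closed subspace of rows $(f,g)\in H^2\oplus H^2$ with $f\equiv\sfc^+_\mu\sfE g$ at every $\mu\in Z$. It is invariant under multiplication by $H^\infty$ and contains $BH^2\oplus BH^2$. By the Beurling--Lax theorem \cite{Lax}, such a space has the form $(H^2\oplus H^2)S$ with an inner $2\times2$ \emph{generator} $S$, which is unique up to a constant unitary factor on the left.

Since $BS^{-1}$ is inner, $\det S$ divides $B^2$. Near $\mu$, the elements of $\cK$ generate all germs that satisfy the congruence, and these germs have codimension $n_\mu$. Hence $\det S$ is a constant multiple of $B$.

It remains to choose the unitary factor. Put $D=\diag(1,\ii)$. By \eqref{symc}, the space $\cK D$ is invariant under $h\mapsto\overline{h(\lambda^*)}$ and $h\mapsto h(\lambda+2K)\Sigma$. Take a point of the middle line at which $B\neq0$, and let $G$ be the generator of $\cK D$ that is positive definite there. The generator $\overline{G(\lambda^*)}$ has the same property, so it equals $G$. Thus $G$ is real on the middle line and $\det G=\pm B$.

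Next, $G(\lambda+2K)=OG(\lambda)\Sigma$ with a constant unitary matrix $O$, which must be real. Taking determinants gives $\det O=-1$. So $O$ is a reflection, and after multiplying $G$ on the left by a real orthogonal matrix we have $O=\sigma_3$. Multiplying by $\sigma_3$ if necessary, we get $\det G=B$. Then $S=DGD^{-1}$ solves the problem.
\end{proof}

The function $B$ is analytic and nonzero near $\lambda=0$. Hence $S$ continues by $S(\bar\lambda)=(S(\lambda)^\dagger)^{-1}$ to a fixed disc around $0$, where it is bounded uniformly in $(x,t)$. We define the unit vector $L^{\sol}$ by
\begin{equation}\label{Lsol}
\sum_{j=1}^3L^{\sol}_j\sigma_j=S(0)\sigma_3S(0)^{-1}.
\end{equation}

\begin{proposition}\label{prop:sol}
$L^{\sol}$ is a smooth solution of \eqref{LL}. It is a multi-soliton if $Z$ is finite modulo $2K$. In general it is a limit of multi-solitons, uniformly on $\R^2$.
\end{proposition}

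\begin{proof}
Suppose first that $Z$ is finite modulo $2K$. Then $Y=S\diag(1/B,1)$ takes values in $SU(2)$ on $\partial\Omega$. By reflection it extends to an elliptic function with
\begin{equation}\label{symY}
Y(\lambda+2K)=\sigma_3Y(\lambda)\sigma_3,\qquad Y(\lambda+2\ii K')=\sigma_1Y(\lambda)\sigma_1 .
\end{equation}
At each $\mu\in Z$, the matrix $Y\big(\begin{smallmatrix}1&0\\-\sfc^+_\mu\sfE/B&1\end{smallmatrix}\big)$ is analytic. This is the classical multi-soliton problem \cite{Mik}.

These conditions form a finite linear system that depends smoothly on $(x,t)$. Its solution space is one-dimensional, because the product of any solution with $Y^{-1}$ is entire and satisfies \eqref{symY}. So $Y$ is smooth in $(x,t)$, up to sign. The logarithmic derivatives of $Y\ee^{-\ii tp\sigma_3}$ in $x$ and $t$ have poles only on $\Lambda$. The dressing argument \cite[Section 4]{DIP} identifies them with the matrices \eqref{Lax} built from $L^{\sol}$, and \eqref{LL} follows.

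In general, exhaust $Z$ by sets $Z_N$ that are finite modulo $2K$, invariant under both symmetries, and contain all zeros on the middle line. Normalize their Blaschke products by $B/B_N>0$ on the middle line, and let $S_N$, $L^N$ be the corresponding solutions. Then $F_N=SS_N^{-1}$ is inner, satisfies \eqref{symF}, and has determinant $B/B_N\to1$. Along any sequence $(x_N,t_N)$, the limit points of $F_N$ are $\pm\one$ by Proposition \ref{prop:rigid}(1). The $F_N$ are uniformly bounded near $0$, so the convergence holds at $0$ too. Hence $L^N\to L^{\sol}$ uniformly on $\R^2$.

Finally, $H_N=S_N\sigma_3S_N^{-1}$ satisfies $\partial_xH_N=[U,H_N]$. So every $x$-derivative of $L^N$ is a polynomial in the Taylor coefficients of $H_N$ at $0$, and these are bounded uniformly in $N,x,t$. The limit is therefore a smooth solution.
\end{proof}

\section{Model problem for a point mass}\label{sec:model}

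For $m>0$ and real $X,T$, put
\[
\Theta=\ee^{-\ii m/\zeta},\qquad \vartheta=X\zeta+T\zeta^2,\qquad \Pi=\tfrac12(\one-\sigma_1),\qquad \cM^0=\one-\Pi+\Theta\Pi .
\]

\begin{rhp}\label{rhpM}
Find $\cM(\zeta)$ such that:
\begin{enumerate}
\item $\cM$ is analytic in $(\C\cup\{\infty\})\setminus\{0\}$ and $\cM(\infty)=\one$;
\item $\cG=\cM\ee^{-\ii\vartheta\sigma_3}(\cM^0)^{-1}$ is entire.
\end{enumerate}
\end{rhp}

For $m=4$, the function $\Theta^{-1/2}\cM$ is the exterior part of the solution of the Riemann--Hilbert problem for the rogue wave of infinite order. By \cite[Section 2]{BLM}, that problem has a unique solution for all real $X,T$; the solution has determinant one and is real analytic in $X,T$. Rescaling $\zeta$ gives the same for every $m$. In particular $\det\cM=\Theta$ and $\det\cG=1$.

The function $\cM(\zeta)\cM(\bar\zeta)^\dagger=\cG(\zeta)\cG(\bar\zeta)^\dagger$ is entire, so it equals $\one$. Also $\cM=\cG\cM^0\ee^{\ii\vartheta\sigma_3}$ is bounded in the upper half-plane. Thus $\cM$ is inner there, and $\|\cM^{\pm1}\|\le\ee^{m/|\zeta|}$ everywhere.

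\begin{proposition}\label{prop:model}
Let $m_\ell\to m>0$ and $|T_\ell|\to\infty$, and let $X_\ell$ be arbitrary. Along a subsequence,
\[
\cM_\ell\to\diag(\Theta^\tau,\Theta^{1-\tau})\quad\text{locally uniformly for }\zeta\ne0,
\]
for some $\tau\in[0,1]$. If $X_\ell=o(|T_\ell|^{2/3})$, then $\tau=\frac12$.
\end{proposition}

\begin{proof}
Put $\cR=\cM\sigma_3\cM^{-1}=\sigma_3+\cR_1\zeta^{-1}+\cR_2\zeta^{-2}+\cdots$. Differentiating $\cM\ee^{-\ii\vartheta\sigma_3}=\cG\cM^0$ in $\zeta$ gives
\begin{equation}\label{poly}
\mathcal P:=\zeta^2\big(\cM'\cM^{-1}-\ii\vartheta'\cR\big)=\zeta^2\cG'\cG^{-1}+\ii m\,\cG\Pi\cG^{-1}.
\end{equation}
So $\mathcal P$ is entire and $\cO(\zeta^3)$ at infinity. It is a polynomial of degree at most three.

By Montel's theorem we may assume that $\cM_\ell\to\cM_\infty$. We may also assume that $\vartheta_\ell'/(|X_\ell|+|T_\ell|)$ converges to a nonzero polynomial $\chi$. Dividing \eqref{poly} by $|X_\ell|+|T_\ell|$, we find that $\zeta^2\chi\cR_\infty$ is a polynomial. Hence $\cR_\infty$ has at most a pole at $0$. It is unitary on the real axis, so there is no pole, and $\cR_\infty=\sigma_3$. Therefore $\cM_\infty$ is diagonal. Its entries are inner divisors of $\Theta$ that equal $1$ at infinity, which proves the first claim.

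Write $\cM=\one-\ii H\zeta^{-1}+\cdots$, so that $H_{11}\to\tau m$. The function $\sigma_3\Theta(\zeta)\cM(-\zeta)\sigma_3$ solves the problem with $X$ replaced by $-X$. Hence $H_{11}=m/2$ when $X=0$.

Next, $\partial_X\cM\,\cM^{-1}-\ii\zeta\cR=\partial_X\cG\,\cG^{-1}$ is entire, so $\partial_XH=-\cR_2$. Since $\cR^2=\one$, this gives $|\partial_XH_{11}|\le\frac12\|\cR_1\|^2$.

Because $\cM$ is inner, the matrix $-\ii\cM'\cM^{-1}$ is positive semidefinite on the real axis, with trace $m/\zeta^2$. So for $|X|\le|T|^{2/3}$ we have $\|\mathcal P\|\le m+3$ on the real interval $|\zeta|\le|T|^{-1/3}$. The coefficient of $\zeta^2$ in $\mathcal P$ is therefore $\cO(|T|^{2/3})$. This coefficient is $-\ii(X\sigma_3+2T\cR_1)$, so $\cR_1=\cO(|T|^{-1/3})$. We conclude that $H_{11}=m/2+\cO(|X||T|^{-2/3})$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec:proof1}

Take any sequence $(x_\ell,t_\ell)$ with $t_\ell\to\infty$. A subscript $\ell$ means evaluation at that point. It suffices to find a subsequence along which $L_\ell-L^{\sol}_\ell\to0$.

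We may assume that $\varkappa_\ell=x_\ell/t_\ell\to\varkappa\in[-\infty,\infty]$, and that
\[
M_\ell\to M_\infty=(u_\infty,v_\infty),\qquad S_\ell\to S_\infty
\]
locally uniformly in $\Omega$. The second limit also holds near $\lambda=0$. Put $\lambda_0=\lambda_0(\varkappa)$, with $\lambda_0(+\infty)=-2K$ and $\lambda_0(-\infty)=0$.

Call the sequence \emph{central} if $\varkappa$ is finite and $|x_\ell-\varkappa t_\ell|\le t_\ell^{1/2}$ for all $\ell$. We may assume that either the sequence is central, or $|x_\ell-\varkappa't_\ell|>t_\ell^{1/2}$ for every real $\varkappa'$ and all large $\ell$.

Let $d^0=\exp\{\ii\rho^{-1}\fm(\{\lambda_0\})w_3(\lambda_0-\lambda)\}$ be the factor of $d$ that comes from a possible point mass at $\lambda_0$.

\begin{proposition}\label{prop:atom}
After passing to a subsequence, there is $\tau\in[0,1]$ such that
\begin{equation}\label{atom}
|u_\infty|\le C|d^0|^\tau,\qquad |v_\infty|\le C|d^0|^{1-\tau}\quad\text{in }\Omega .
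\end{equation}
For a central sequence, $\tau=\frac12$.
\end{proposition}

\begin{proof}
If $\fm(\{\lambda_0\})=0$, take $\tau=\frac12$. Otherwise $\sfa(\lambda_0)=0$, and in particular $\varkappa$ is finite. By \eqref{sym} it is enough to prove \eqref{atom} near $\lambda_0$.

The stationary point of $p$ is nondegenerate. So there are conformal coordinates $\xi_\ell$ in a fixed disc around $\lambda_0$, real and increasing on the real axis and convergent as $\ell\to\infty$, in which $p_\ell=\mathrm{const}-\xi_\ell^2$. Put $\zeta=\xi_\ell-\xi_\ell(\lambda_0)$. Then
\[
\sfE_\ell=\ee^{\ii\alpha_\ell}\ee^{2\ii\vartheta_\ell(\zeta)},\qquad T_\ell=-t_\ell,\qquad X_\ell=-2t_\ell\xi_\ell(\lambda_0)=\cO(|x_\ell-\varkappa t_\ell|),
\]
with real $\alpha_\ell$. Put $m_\ell=\fm(\{\lambda_0\})\xi_\ell'(\lambda_0)$. Then $d^0/\Theta_\ell(\zeta)$ is analytic and nonzero near $\lambda_0$, so $\sfa/\Theta_\ell$ is bounded there.

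Apply Proposition \ref{prop:local} at $\lambda_0$, and let $h=(f,g)$ be a row of the matrix $(u_\ell,\ee^{\ii\alpha_\ell}\sfc\,v_\ell)$. By \eqref{local}, $(f\ee^{-\ii\vartheta_\ell}-g\ee^{\ii\vartheta_\ell})/\Theta_\ell$ is bounded in a fixed half-disc $|\zeta|\le\delta$, $\Im\zeta>0$. Hence
\[
h\cM_\ell^{-1}=h\,\ee^{-\ii\vartheta_\ell\sigma_3}\big(\one-\Pi+\Theta_\ell^{-1}\Pi\big)\cG_\ell^{-1}
\]
is bounded there, for each $\ell$. On the boundary of the half-disc, except at $\zeta=0$, we have $\|\cM_\ell^{-1}\|\le\ee^{m_\ell/\delta}$. By the maximum principle, $|h\cM_\ell^{-1}|\le C$ with $C$ independent of $\ell$. Now let $\ell\to\infty$, and use Proposition \ref{prop:model} and $\sfc(\lambda_0)\ne0$.
\end{proof}

Put $D^{\fa}=d^{\fa}_{\lambda_0}(d^0)^{\tau-1/2}$ and $D^{\sw}=d^{\sw}_{\lambda_0}(d^0)^{1/2-\tau}$, so that $D^{\fa}D^{\sw}=d$.

\begin{proposition}\label{prop:divide}
We have $|u_\infty|\le|D^{\fa}|$ and $|v_\infty|\le|D^{\sw}|$ in $\Omega$.
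\end{proposition}

\begin{proof}
The two bounds have the same proof, and we give the first. We claim that
\begin{equation}\label{limsup}
\limsup_{\lambda\to\eta}|u_\infty/\sfa|\le1,\qquad -2K<\eta<\lambda_0 .
\end{equation}
Fix $\varepsilon>0$, and apply Proposition \ref{prop:local} in a small closed half-disc $D$ centered at $\eta$. For large $\ell$ we have $\vel>\varkappa_\ell+c$ in $D$. By \eqref{modE}, $|\sfE_\ell|\le1$ in $D$ and $\sfE_\ell\to0$ in its interior. So $|\psi_\ell|\le C/|\sfa|$, and $\psi_\ell\to u_\infty/\sfa$ off the zeros of $\sfa$. On the diameter, $|\psi_\ell|\le1+\varepsilon$ if $D$ is small.

The function $\log|\psi_\ell|$ is subharmonic. It is therefore at most $\log(1+\varepsilon)$ plus the Poisson integral in $D$ of $\log^+(C/|\sfa|)$ over the arc. This integral is finite, because $\sfa$ is bounded and not identically zero. It does not depend on $\ell$, and it tends to zero at $\eta$. This proves \eqref{limsup}.

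Now consider the subharmonic function $h=\log|u_\infty/D^{\fa}|$ on the annulus $\Omega/2K\Z$. Let $Q$ be the finite set of boundary points $0$, $\lambda_0$, $0^*$, $\lambda_0^*$. Then $\limsup h\le0$ at every boundary point outside $Q$. On $(-2K,\lambda_0)$ this follows from \eqref{limsup} and $|\sfa|\le|D^{\fa}|$. On $(\lambda_0,0)$ it holds because $|D^{\fa}|\to1$ there. The other circle follows by symmetry.

By \eqref{atom}, $h$ is at most the Poisson integral $P[\mathfrak n]$ of a positive measure $\mathfrak n$ with no mass on $Q$. Indeed, one can take the measure of $D^{\fa}/(d^0)^\tau$ plus a multiple of arc length. Let $\mathfrak n'$ be the restriction of $\mathfrak n$ to a small neighborhood of $Q$. Then $\limsup(h-P[\mathfrak n'])\le0$ at every boundary point, so $h\le P[\mathfrak n']$. Shrinking the neighborhood gives $h\le0$.
\end{proof}

Put $\widehat M_\ell=M_\ell\diag(D^{\fa},D^{\sw})^{-1}$. Its limit $\widehat M_\infty$ has columns of norm at most one, determinant $B$ and the symmetries \eqref{sym}. So does $S_\infty$.

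Fix $\mu\in Z$. A row $(f,g)$ of $\widehat M_\ell$ and a row $(f',g')$ of $S_\ell$ satisfy
\[
f\equiv\sfc_\mu\frac{D^{\sw}}{D^{\fa}}\,\sfE_\ell\,g,\qquad f'\equiv\sfc^+_\mu\sfE_\ell\,g'\qquad\text{at }\mu .
\]
If the sequence is central and $\vel(\mu)=\varkappa$, then $\tau=\frac12$. By \eqref{cplus} the two congruences coincide, so $fg'-gf'\equiv0$.

In every other case, $|x_\ell-t_\ell\vel(\mu)|>t_\ell^{1/2}$ for large $\ell$. By \eqref{modE}, the Taylor coefficients at $\mu$ of order less than $n_\mu$ of one of the functions $\sfE_\ell^{\pm1}$ are
\begin{equation}\label{jets}
\cO\big((|x_\ell|+t_\ell)^{n_\mu}\ee^{-c|x_\ell-t_\ell\vel(\mu)|}\big),
\end{equation}
which tends to zero. The same bound then holds for $f$ and $f'$, or for $g$ and $g'$.

In all cases $\widehat M_\infty\adj S_\infty\equiv0$ at $\mu$. Proposition \ref{prop:rigid}(2) gives $\widehat M_\infty=\pm S_\infty$, and therefore
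\[
M_\infty\sigma_3M_\infty^{-1}=S_\infty\sigma_3S_\infty^{-1}.
\]
Evaluate this identity at $\lambda=\ii y$. By \eqref{wkb}, \eqref{Lsol} and the uniform bound on $S$ near $0$, we get $\limsup|L_\ell-L^{\sol}_\ell|\le Cy^{1/2}$. Letting $y\downarrow0$ proves Theorem \ref{thm1}. \qed

\section{Nonlinear steepest descent analysis}\label{sec:NSD}

We treat Theorem \ref{thm2} (\emph{case A}) and Theorem \ref{thm3} (\emph{case B}) together. In case B we put $I=\R$ and $B^{\sw}=1$. All estimates are uniform for $\varkappa\in I$ and large $t$. We write $\langle z\rangle=(1+|z|^2)^{1/2}$, and $\sigma_+$, $\sigma_-$ for the upper and lower triangular matrix units.

\subsection{Lens opening}
Let $\cC$ be the crescent around $(-2K,0)$ on which $|\Im z|\le\delta$, and let $\cC^+$ be its upper half. In a fixed $z$-neighborhood of $\lambda_0(\varkappa)$, the function $\nu$ has bounded $z$-derivatives, and $-\partial_z^2p=2\omega''\ge c$ by Appendix \ref{app:ell}. So $z_1=z(\lambda_1)$ is well defined and lies within $\cO(t^{-1}\log t)$ of $z(\lambda_0)$.

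For small $\delta$, the zeros of $\sfa$ in $\cC^+$ lie in a fixed bounded set and satisfy $|\Re z-z_1|\ge c_0$, with $c_0>0$ independent of $\delta$. They lie to the left of $z_1$ exactly when $\vel>\varkappa$. We take $\delta\ll c_0$. We choose $\delta$ and $\delta'\in(0,\delta)$ so that $\sfa$ has no zeros with $\delta'\le\Im z\le\delta$. In case B we arrange that it has none in $\cC^+$.

Let $\hat\nu(z)$ be the quadratic Taylor polynomial of $\nu$ at $z_1$, and put $\hat p=p+\frac{\log t}{2t}\hat\nu$. Define
\[
\xi=\xi_1+\ii\xi_2=(z-z_1)\Big(-\int_0^1(1-y)\,\hat p''\big(z_1+y(z-z_1)\big)\dd y\Big)^{1/2},\qquad s=2t^{1/2}\xi .
\]
On a thin strip, $-\hat p''$ stays in a compact subset of a narrow sector around the positive axis. So $\dd\xi/\dd z$ stays in a compact subset of the right half-plane, and $\xi$ is a uniformly bi-Lipschitz conformal coordinate on $\cC$. We have $\hat p=\hat p(z_1)-\xi^2$, and
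\begin{equation}\label{Exi}
\sfE=\ee^{2\ii t\hat p(z_1)}\ee^{-\ii s^2/2}\,t^{-\ii\hat\nu},\qquad \frac{\dd\xi}{\dd\lambda}(\lambda_1)=(\varphi/2)^{1/2}.
\end{equation}
Since $|\Im\hat\nu|\le C|\xi_2|(1+|\xi_1|)$, it follows that
\begin{equation}\label{decay}
|\sfE^{\pm1}|\le C\ee^{-t|\xi_1\xi_2|}\qquad\text{for }0\le\xi_2\le\mp\xi_1 .
\end{equation}

\begin{proposition}\label{prop:ext}
There are smooth functions $\tilde\sfb$, $\tilde\sfb'$ on $\cC^+$, independent of $(x,t)$ and equal to $\sfb$, $\bar\sfb$ on the real axis, with the following properties. They and their derivatives are $\cO(\langle z\rangle^{-2})$,
\[
|\db\tilde\sfb|+|\db\tilde\sfb'|\le C|\sfa|\,|\Im z|^4\langle z\rangle^{-2},
\]
and the vectors $(u-\tilde\sfb\sfE v)/\sfa$ and $(v-\tilde\sfb'\sfE^{-1}u)/\sfa$ are continuous on $\cC^+$.
\end{proposition}

\begin{proof}
Extend a smooth function $f$ from the real axis by $\sum_{j\le4}f^{(j)}(\Re z)(\ii\Im z)^j/j!$. The $\db$ derivative of this extension is $\cO(|\Im z|^4|f^{(5)}(\Re z)|)$. For large $|\Re z|$, let $\tilde\sfb$ be this extension of $\sfb$.

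For bounded $\Re z$, extend $v_0^\perp$ instead, and divide by a scalar to obtain $\psi_0$ with $\det(\psi_0,v_0)=1$. Then $\db\psi_0=gv_0$ with $g=\cO(|\Im z|^4)$. Put $\tilde\sfb=\det(\psi_0,u_0)$. Then $\db\tilde\sfb=-g\sfa$. As in Proposition \ref{prop:local}, $(u-\tilde\sfb\sfE v)/\sfa=\ee^{\ii tp}\Phi\psi_0$, which is continuous.

The two extensions differ by $\cO(|\Im z|^5)$, so they can be glued in a region where $\sfa\neq0$. The construction of $\tilde\sfb'$ is the same.
\end{proof}

Put $\sfa^{\sw}=B^{\sw}d^{\sw}_{\lambda_1}$, $\sfa^{\fa}=\sfa/\sfa^{\sw}$ and $\widehat M=M\diag(\sfa^{\fa},\sfa^{\sw})^{-1}$. On the part $\xi_1\le0$ of $\cC^+$, the function $|\sfa^{\sw}|$ is bounded above and below, and it equals one on the real axis. The same holds for $|\sfa^{\fa}|$ on the part $\xi_1\ge0$.

Let $\chi=\chi_0\chi_1$, with smooth cutoffs chosen as follows. The function $\chi_0$ depends on $|\xi_2/\xi_1|$; it equals $1$ below $\frac12$ and $0$ above $1$. The function $\chi_1$ depends on $|\Im z|$; it equals $1$ below $\delta'$ and $0$ near $\delta$. On $\cC^+$ define
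\[
\mathcal T=\widehat M(\one-\chi N),\qquad
N=\begin{cases}(\tilde\sfb/\sfa)(\sfa^{\sw})^2\,\sfE\,\sigma_-,&\xi_1<0,\\
(\tilde\sfb'/\sfa)(\sfa^{\fa})^2\,\sfE^{-1}\sigma_+,&\xi_1>0 .\end{cases}
\]

\begin{proposition}\label{prop:T}
The function $\mathcal T$ is uniformly bounded on $\cC^+$ and continuous except at $\lambda_1$. It takes values in $SU(2)$ on the real axis, and $\db\mathcal T=-\mathcal T\,\db(\chi N)$. Moreover $\chi\db N=\cO(t^{-2}\langle z\rangle^{-2})$. Outside any fixed disc around $\xi=0$, $N\db\chi=\cO(\ee^{-ct}\langle z\rangle^{-2})$.
\end{proposition}

\begin{proof}
By symmetry it suffices to consider $\xi_1\le0$. There
\[
\mathcal T=(\psi,v)(\sfa^{\sw})^{\sigma_3},\qquad \psi=(u-\chi\tilde\sfb\sfE v)/\sfa .
\]
On the real axis $\psi=v^\perp$ by \eqref{realrel}, so $\mathcal T\in SU(2)$.

The zeros of $\sfa$ in this part of $\cC^+$ lie in a rectangle of bounded size, based on the real axis, on which $\chi=1$. Outside the rectangle and on its three nonreal sides we have $|\sfa|\ge c$, so $\psi$ is bounded there by \eqref{decay}. Inside it, $\psi$ is continuous and $\db\psi=-(\db\tilde\sfb/\sfa)\sfE v$ is bounded. Subtracting the Cauchy transform of $\db\psi$ and applying the maximum principle, we find that $\psi$ is uniformly bounded.

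The equation for $\mathcal T$ holds because $N$ is a multiple of a fixed nilpotent matrix. The estimates follow from \eqref{decay}, Proposition \ref{prop:ext} and the bound $\xi_2^4\ee^{-t\xi_2^2}\le Ct^{-2}$.
\end{proof}

We extend $\mathcal T$ and $N$ to the lower half of $\cC$ by the reflection
\begin{equation}\label{refl}
F(\bar\lambda)=\sigma_2\overline{F(\lambda)}\sigma_2 .
\end{equation}
Since $SU(2)$ is fixed by this reflection, $\mathcal T$ has no jump.

\subsection{Global parametrix}
Put $Y=(\ii\sigma_1)^n$ in case A, and $Y=S\diag(1/B,1)$ in case B. In both cases $Y$ is analytic and uniformly bounded near $\cC$, and it satisfies \eqref{refl}. The function $\widehat MY^{-1}$ has determinant one and the symmetries \eqref{symF}. In case A this uses $B^{\sw}(\lambda+2K)=(-1)^nB^{\sw}(\lambda)$.

Modulo $2K$, only finitely many points of $Z$ lie outside $\cC^+$ and its image under $\lambda\mapsto\lambda^*$. We call them the \emph{outer zeros}.

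\begin{proposition}\label{prop:poles}
The coefficients of the principal parts of $\widehat MY^{-1}$ at the outer zeros are $\cO(\varepsilon_t)$, where $\varepsilon_t=\ee^{-ct}$ in case A and $\varepsilon_t=t^{-1}\log t$ in case B.
\end{proposition}

\begin{proof}
In case A, a zero with $\vel>\varkappa$ gives a pole of $u/\sfa^{\fa}$ only, and a zero with $\vel<\varkappa$ gives a pole of $v/\sfa^{\sw}$ only. The claim follows from \eqref{cong} and \eqref{jets}, since $|x-t\vel(\mu)|\ge c(|x|+t)$.

In case B, the entries of $B\widehat MY^{-1}$ are $\pm(fg'-gf')$. Here $(f,g)$ is a row of $M\diag(d^{\fa}_{\lambda_1},d^{\sw}_{\lambda_1})^{-1}$ and $(f',g')$ is a row of $S$. At $\mu$ we have
\[
f\equiv\kappa\,\sfc^+_\mu\sfE g,\qquad f'\equiv\sfc^+_\mu\sfE g' .
\]
The factor $\kappa$ is analytic and bounded above and below. Since $\nu$ is bounded, \eqref{cplus} gives $\kappa=1+\cO(|\varkappa-\vel(\mu)|+t^{-1}\log t)$. Now $fg'-gf'\equiv(\kappa-1)gf'$. If $|x-t\vel(\mu)|\le C_1\log t$, then $\kappa-1=\cO(t^{-1}\log t)$. Otherwise, for $C_1$ large, \eqref{jets} shows that the relevant Taylor coefficients of $g$ or of $f'$ are $\cO(t^{-1})$.
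\end{proof}

\subsection{Local parametrix}
By \eqref{kernel}, the form $\rho^{-1}w_3(\eta-\lambda)\dd\eta$ differs from $\dd\xi(\eta)/(\xi(\eta)-\xi(\lambda))$ by a bounded multiple of $\dd\xi(\eta)$ that is analytic in $\lambda$. Also $\nu-\hat\nu$ vanishes to third order at $\lambda_1$. So \eqref{factor} gives, for small $\xi$,
\begin{equation}\label{as}
1/\sfa^{\sw}=(-\xi)^{\ii\hat\nu}\exp\big\{\ii(h_0+h_1\xi)+\cO(\xi^2)\big\},
\end{equation}
with bounded real constants $h_0,h_1$. By \eqref{theta} and \eqref{Exi}, $\gamma=-h_0-\frac12\nu_1\log(\varphi/2)$.

We insert \eqref{Exi} and \eqref{as} into $N$. The powers combine as
\[
t^{-\ii\hat\nu}(-\xi)^{-2\ii\hat\nu}=(-s/2)^{-2\ii\hat\nu},
\]
so that no $\log t$ remains. This is the purpose of the correction in $\lambda_1$.

For $\xi_1>0$, the coefficient of $\sigma_+$ is $\tilde\sfb'\sfa\,(\sfa^{\sw})^{-2}\sfE^{-1}$, and $\tilde\sfb'\sfa$ extends $\bar\sfr\,\ee^{-2\pi\nu}$. To first order in $\xi$, the factor $\ee^{-2\pi\nu}$ is cancelled by $(-s)^{2\ii\hat\nu}=\ee^{2\pi\hat\nu}s^{2\ii\hat\nu}$. After the reflection \eqref{refl}, one formula therefore covers both sectors in which $N$ is lower triangular. Let $s^\sharp=\pm s$, with the sign for which $\Re s^\sharp>0$. Then, for small $\xi$,
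\begin{equation}\label{N21}
N_{21}=\mp(s^\sharp)^{-2\ii\nu_1}\ee^{-\ii s^2/2}\Big[q+t^{-1/2}s\,(q_1+q_2\log s^\sharp)+\cO\big(t^{-1}|s|\ee^{C|s|}\big)\Big],
\end{equation}
where $q_1,q_2$ are bounded constants and
\begin{equation}\label{q}
q=\sfr(\lambda_1)\exp\big\{\ii\big(2tp(\lambda_1)+\nu_1\log(2\varphi t)+2\gamma\big)\big\}.
\end{equation}
The entry $N_{12}$ is determined by \eqref{refl}. We write $N^0$ and $t^{-1/2}N^1$ for the parts of $N$ that come from the first two terms in \eqref{N21}. Note that $N^0$ is odd in $s$ and $N^1$ is even.

Appendix \ref{app:pc} provides a bounded function $P(s)$ of determinant one that satisfies \eqref{refl} and
\begin{equation}\label{P}
\begin{gathered}
\db P=-P N^0\db\chi_0,\qquad P(-s)=\sigma_3P(s)\sigma_3,\\
\log P=\frac{P_1}{s}+\frac{P_2}{s^2}+\cO(s^{-3}),\qquad P_1=\ii\nu_1^{1/2}(\sigma_1\sin\theta-\sigma_2\cos\theta).
\end{gathered}
\end{equation}
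Here $P_2$ is diagonal. By \eqref{q}, $\theta$ is the phase \eqref{theta}.

Fix $\delta_1>0$ so small that the disc $|\xi|\le2\delta_1$ lies in $|\Im z|<\delta'$. Let $\chi_2(|\xi|)$ be a smooth cutoff equal to $1$ for $|\xi|\le\delta_1$ and to $0$ for $|\xi|\ge2\delta_1$. The local parametrix is $\widetilde P=P$ for $|\xi|\le\delta_1$, and $\widetilde P=\exp(\chi_2\log P)$ elsewhere.

\subsection{Small norm problem}
Put $R=\mathcal T\widetilde P^{-1}Y^{-1}$ on $\cC$. Transport this definition by \eqref{symF} to the images of $\cC^+$ in $\Omega$. Put $R=\widehat MY^{-1}$ in the rest of $\Omega$, and extend $R$ to $\C$ by \eqref{refl}.

Then $\det R=1$ and $R$ satisfies \eqref{symY}. On $\C/\Lambda$ it is analytic outside $\cC$, apart from the poles of Proposition \ref{prop:poles}. It is uniformly bounded on $\cC$. It is continuous on $\cC\setminus\{\lambda_1\}$, and also at the tip $\lambda=0$, because $\sfb$ and $\nu$ vanish there to infinite order. By Proposition \ref{prop:jost}(3),
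\begin{equation}\label{recon}
\mathbf L=R(0)\,Y(0)\sigma_3Y(0)^{-1}R(0)^{-1}.
\end{equation}

In the coordinate $\xi$ we have $\db R=RYWY^{-1}$, where
\[
W=-\widetilde P\,\db(\chi N)\widetilde P^{-1}-\db\widetilde P\,\widetilde P^{-1}.
\]
For $|\xi|\le\delta_1$ this equals $-P\big((N-N^0)\db\chi_0+\chi_0\db N\big)P^{-1}$. On the support of $\db\chi_0$ we have $|\db\chi_0|\le Ct^{1/2}/|s|$, and the exponential in \eqref{N21} has Gaussian decay. So Proposition \ref{prop:T}, \eqref{N21} and \eqref{P} give
\begin{equation}\label{W}
W=-\db\chi_2\Big(\frac{P_1}s+\frac{P_2}{s^2}\Big)+W_1+W_2,\qquad W_1=-t^{-1/2}PN^1P^{-1}\db\chi_0,
\end{equation}
with
\[
|W_1|\le C\big(1+|\log|s||\big)\ee^{-c|s|^2},\qquad
|W_2|\le Ct^{-1/2}\ee^{-c|s|^2}+Ct^{-3/2}\big(\langle z\rangle^{-2}+\langle\xi\rangle^{-2}\big).
\]
The matrix $N^1$ is even and off-diagonal, and $\db\chi_0$ is odd. Hence $W_1(-s)=\sigma_3W_1(s)\sigma_3$, and
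\begin{equation}\label{parity}
\iint_\C W_1\,\dd^2\xi\quad\text{is diagonal}.
\end{equation}

Write $F=F_0\one+\sum F_j\sigma_j$ for any matrix $F$. The Cauchy formula \eqref{cauchy} and Proposition \ref{prop:poles} give, for $\lambda\in\cC\cup\{0\}$ and $j=1,2,3$,
\begin{equation}\label{Rj}
R_j(\lambda)=\frac1{\pi\rho}\iint_{\cC}w_j(\lambda-\eta)\frac{\dd\eta}{\dd\xi}\,\big(RYWY^{-1}\big)_j(\eta)\,\dd^2\xi+\cO(\varepsilon_t).
\end{equation}
The kernel is bounded by \eqref{kernel}, and $R$ is already known to be bounded. So \eqref{W} gives $R_j=\cO(t^{-1/2})$. Since $R_0^2=1+\sum R_j^2$, and $R$ is continuous on a connected set, we may change the sign of $R$ if necessary and obtain
\begin{equation}\label{R1}
R=\one+\cO(t^{-1/2}),\qquad R_0=1+\cO(t^{-1})\qquad\text{on }\cC\cup\{0\}.
\end{equation}

\section{Proof of Theorems \ref{thm2} and \ref{thm3}}\label{sec:proof2}

Take $\lambda=0$ or $|\xi(\lambda)|\ge\delta_1$. Then $W_1$ and $W_2$ contribute $\cO(t^{-1})$ to \eqref{Rj}. So do the term with $P_2$ and, by \eqref{R1}, the replacement of $R$ by $\one$. Hence
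\begin{equation}\label{Rmain}
R_j(\lambda)=-\frac1{\pi\rho}\iint w_j(\lambda-\eta)\frac{\dd\eta}{\dd\xi}\,\big(YP_1Y^{-1}\big)_j\,\frac{\db\chi_2}{s}\,\dd^2\xi+\cO(t^{-1}+\varepsilon_t).
\end{equation}
For analytic $h$ one has $-\pi^{-1}\iint h\,\xi^{-1}\db\chi_2\,\dd^2\xi=h(0)$. Define $\mathbf n$ and $\mathbf w$ as in Theorem \ref{thm3}, with the present $Y$. Using \eqref{Exi}, \eqref{P} and the oddness of $w_j$, we obtain
\begin{equation}\label{R0}
R_j(0)=-\tfrac{\ii}2A\,\mathbf w_j+\cO(t^{-1}+\varepsilon_t).
\end{equation}
Let $L^0$ be the vector with $\sum L^0_j\sigma_j=Y(0)\sigma_3Y(0)^{-1}$. Then \eqref{recon} gives
\begin{equation}\label{final}
L=L^0+A\,\mathbf w\times L^0+\cO(t^{-1}+\varepsilon_t).
\end{equation}
In case B we have $L^0=L^{\sol}$, and this is Theorem \ref{thm3}.

In case A, $Y$ is constant, and conjugation by $Y$ preserves diagonal and off-diagonal matrices. The integral in \eqref{Rmain} vanishes for $j=3$. So on the support of $\db\chi_2$, the diagonal part of $R$ is $\one+\cO(t^{-1})$ and its off-diagonal part is $\cO(t^{-1/2})$. We now evaluate \eqref{Rj} again at $\lambda=0$, for $j=1,2$, taking the terms of \eqref{W} in turn.

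In the term with $P_1$, only the diagonal part of $R$ contributes. This term therefore gives the main term of \eqref{R0} with an error $\cO(t^{-3/2})$. In the term with $P_2$, only the off-diagonal part of $R$ contributes, and the result is $\cO(t^{-3/2})$.

In the term with $W_1$, replace $R$ by $\one$ and the kernel by its value at $\xi=0$. The error is
\[
\cO\Big(t^{-1/2}\iint(1+|s|)|W_1|\,\dd^2\xi\Big)=\cO(t^{-3/2}).
\]
What remains is exponentially small by \eqref{parity}. Finally, $W_2$ contributes $\cO(t^{-3/2})$.

So \eqref{R0} holds for $j=1,2$ with an error $\cO(t^{-3/2})$, while $R_3(0)=\cO(t^{-1})$. Hence the first two components of \eqref{final} also hold with an error $\cO(t^{-3/2})$. Here
\[
L^0=(0,0,(-1)^n),\qquad \mathbf n=(\sin\theta,-(-1)^n\cos\theta,0),
\]
which gives the formulas for $L_1$ and $L_2$. The formula for $L_3$ follows from $|L|=1$. This proves Theorem \ref{thm2}. \qed

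\begin{proof}[Proof of Corollary \ref{cor}]
Both $\lambda_1-\lambda_0$ and $\varphi-\varphi_0$ are $\cO(t^{-1}\log t)$. By Taylor's formula, the value of $2tp+\nu\log t$ at $\lambda_1$ exceeds its value at $\lambda_0$ by
\[
\frac{\nu'(\lambda_0)^2\log^2t}{4\varphi_0t}+\cO(t^{-2}\log^3t).
\]
The other ingredients of $A\ee^{\ii\theta}$ are smooth functions of the point and of $\varphi$. This includes $\nu^{1/2}\ee^{\ii(\arg\sfr-\arg\Gamma(\ii\nu))}$, which is $\sfr$ times a smooth function of $|\sfr|^2$. So, up to $\cO(t^{-3/2}\log t)$, the two formulas differ by the displayed shift of $\theta$. Finally, $\nu'(\lambda_0)\ne0$ implies $\nu(\lambda_0)\neq0$, and $w_1,w_2$ do not vanish on the real axis.
\end{proof}

\appendix

\section{Jacobi elliptic functions}\label{app:ell}

The following facts are standard \cite[Chapter 22]{DLMF}. The functions $w_j$ are odd and real on $\partial\Omega$. They have simple poles on $\Lambda$, and $w_j=\rho/\lambda+\cO(\lambda)$ near $0$. The shifts by $2K$ and $2\ii K'$ send $(w_1,w_2,w_3)$ to $(-w_1,-w_2,w_3)$ and $(w_1,-w_2,-w_3)$ respectively. In $\Omega$ we have $\Im w_3<0$.

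The function $z=-w_3$ is univalent on $\{|\Im\lambda|<K'\}/2K\Z$ and maps $(-2K,0)$ increasingly onto $\R$. With $k'^2=1-k^2$, near this interval
\[
w_1w_2=\omega(z)=\sqrt{(z^2+\rho^2)(z^2+\rho^2k'^2)},\qquad \frac{\dd z}{\dd\lambda}=\frac\omega\rho,\qquad p=-\varkappa z-2\omega .
\]
On the real axis $\vel=-2\omega'$. Writing $\omega^2=z^4+\alpha z^2+\beta$, one finds
\[
\omega^3\omega''=2z^6+3\alpha z^4+6\beta z^2+\alpha\beta .
\]
So $\omega''$ is bounded above and below by positive constants on $\R$, and it tends to $2$ at infinity.

The map $z$ is Lipschitz into the Riemann sphere. So for $\lambda,\eta$ near the real axis,
\[
|z(\lambda)-z(\eta)|\le C\langle z(\lambda)\rangle\langle z(\eta)\rangle\operatorname{dist}(\lambda-\eta,\Lambda).
\]
Since $|\dd\eta/\dd z|\le C\langle z(\eta)\rangle^{-2}$, it follows that
\begin{equation}\label{kernel}
\Big|w_j(\lambda-\eta)\frac{\dd\eta}{\dd z}\Big|\le C\big(1+|z(\lambda)-z(\eta)|^{-1}\big).
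\end{equation}

If $F$ satisfies \eqref{symY}, then $w_j(\lambda-\eta)F_j(\eta)$ is $\Lambda$-periodic in $\eta$. Stokes' theorem on $\C/\Lambda$ gives, for $j=1,2,3$,
\begin{equation}\label{cauchy}
F_j(\lambda)=\frac1{\pi\rho}\iint_{\C/\Lambda}w_j(\lambda-\eta)\,\db F_j(\eta)\,\dd^2\eta+\frac1\rho\sum_\mu\operatorname*{res}_{\eta=\mu}w_j(\lambda-\eta)F_j(\eta).
\end{equation}
The sum runs over the poles of $F$, and $\db F_j$ is taken away from them.

\section{Parabolic cylinder parametrix}\label{app:pc}

Let $q\in\C$ and $\nu_1=\frac1{2\pi}\log(1+|q|^2)$, and let $N^0$ be as in section \ref{sec:NSD}. We use the classical model problem \cite{Its}; see also \cite{BJM} and \cite[Appendix C]{DIP}. There is a function $\mathcal Y(s)$ of determinant one, analytic off the real axis, with
\[
\mathcal Y_+=\mathcal Y_-\begin{pmatrix}1+|q|^2&\bar q\,\ee^{\ii s^2/2}\\ q\,\ee^{-\ii s^2/2}&1\end{pmatrix},
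\]
such that $P=\mathcal Y\,(-s)^{-\ii\nu_1\sigma_3}(\one-\chi_0N^0)$ is bounded and has an asymptotic expansion $\one+P_1/s+\cdots$ at infinity. The estimates are uniform for bounded $q$.

The function $P$ has no jump and solves the $\db$ equation in \eqref{P}. By Liouville's theorem it is the only bounded solution that tends to $\one$. The equation is invariant under \eqref{refl} and, because $N^0$ is odd, under $P\mapsto\sigma_3P(-s)\sigma_3$. So $P$ has both symmetries. Consequently $P_1$ is off-diagonal and skew-Hermitian, and $P_2$ is diagonal.

We recompute $\beta=(P_1)_{12}$ for $q\neq0$, in order to fix the signs. The matrix $\Psi=\mathcal Y\ee^{\ii s^2\sigma_3/4}$ has a constant jump and satisfies $\Psi'=\frac\ii2(s\sigma_3+[P_1,\sigma_3])\Psi$. Hence $\Psi_{21}=\ii\beta^{-1}(\Psi_{11}'-\frac{\ii s}2\Psi_{11})$. In the upper and lower half-planes,
\[
\Psi^+_{11}=\ee^{3\pi\nu_1/4}D_{\ii\nu_1}(\ee^{-\ii\pi/4}s),\qquad
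\Psi^-_{11}=\ee^{-\pi\nu_1/4}D_{\ii\nu_1}(\ee^{3\ii\pi/4}s).
\]
The jump gives $q=\Psi^-_{11}\Psi^+_{21}-\Psi^-_{21}\Psi^+_{11}$. The Wronskian of $D_a(y)$ and $D_a(-y)$ is $\sqrt{2\pi}/\Gamma(-a)$. Therefore
\[
\beta=\frac{\sqrt{2\pi}\,\ee^{5\ii\pi/4+\pi\nu_1/2}}{q\,\Gamma(-\ii\nu_1)}=-\nu_1^{1/2}\ee^{-\ii\theta},\qquad
\theta=\arg q-\frac\pi4-\arg\Gamma(\ii\nu_1).
\]
This is the formula for $P_1$ in \eqref{P}.

\section{Proof of Proposition \ref{prop:jost} and global existence}\label{app:proofs}

The energy density $e=|\partial_xL|^2+(J_3-J_1)L_1^2+(J_3-J_2)L_2^2$ satisfies
\begin{equation}\label{energy}
\partial_te=2\partial_x(\partial_tL\cdot\partial_xL).
\end{equation}
So $\partial_xL$, $L_1$ and $L_2$ are bounded in $L^2(\R)$ uniformly in $t$.

\begin{proof}[Proof of Proposition \ref{prop:jost}]
We use the gauge transformation of \cite{ZT}. Let $g\in SU(2)$ solve $\partial_xg=\frac12(\partial_x\mathbf L)\mathbf Lg$ with $g(-\infty)=\one$. Then $g\sigma_3g^{-1}=\mathbf L$, and $g^{-1}\partial_xg$ is off-diagonal. The substitution $\Psi=g\phi$ gives
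\begin{gather*}
\partial_x\phi=(-\ii w_3\sigma_3+Q)\phi,\\
Q=-g^{-1}\partial_xg-\ii g^{-1}\big((w_1-w_3)L_1\sigma_1+(w_2-w_3)L_2\sigma_2\big)g .
\end{gather*}
The potential $Q$ is a Schwartz function of $x$. It is analytic in $\lambda$ off $\Lambda$ and also at $\lambda=0$, where it is off-diagonal. After its diagonal part is removed by a diagonal gauge, this is a Zakharov--Shabat system with spectral parameter $z=-w_3$, whose potential depends analytically on $\lambda$.

We use the following standard facts about such systems \cite[Part I, Chapter I]{FT}. The normalized Jost vectors are analytic in $\Im z>0$, are smooth up to the real axis, and tend to the coordinate vectors as $z\to\infty$. The coefficient $\sfb$ is a Schwartz function of $z$, and $\sfa$ has bounded derivatives. All of these depend analytically on the potential.

These facts give (5), the first sentence of (3), and the regularity in (1) near $0$ and off $\Lambda$. The identities $U(\lambda+2K)=\sigma_3U(\lambda)\sigma_3$ and $U(\lambda^*)=\sigma_3\overline{U(\lambda)}\sigma_3$ give (2), and hence the regularity at the other points of $\Lambda$. On $\partial\Omega$ the matrices $U\pm\ii w_3$ are skew-Hermitian, so $|u|=|v|=1$. The maximum principle on $\Omega/2K\Z$ completes (1).

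For real $\lambda$, the vector $(\partial_t-V)(u\ee^{-\ii tp})$ solves the $x$-equation and vanishes at $+\infty$, so it is zero. The same argument applies to $v\ee^{\ii tp}$ at $-\infty$. This proves (4) on the real axis, and hence in $\Omega$.

It remains to prove \eqref{wkb}. At $\lambda=\ii y$ we have $w_3=-\ii\kappa$ with $\kappa\sim\rho/y$, and $\|Q\|_{L^2}\le C$ uniformly in $t$. The ratio $h=\phi_2/\phi_1$ of the components of $g^{-1}u$ satisfies
\[
\partial_xh=2\kappa h+\cO\big(|Q|(1+|h|^2)\big),\qquad h(+\infty)=0 .
\]
As long as $|h|\le1$ on $[x,\infty)$, this gives
\[
|h(x)|\le C\int_x^\infty\ee^{-2\kappa(x'-x)}|Q|\,\dd x'\le C\kappa^{-1/2}.
\]
For small $y$, the bound therefore holds for all $x$ by continuity. So the direction of $u$ is within $\cO(y^{1/2})$ of the eigenvector of $\mathbf L$ with eigenvalue $1$. In the same way, the direction of $v$ is within $\cO(y^{1/2})$ of the eigenvector with eigenvalue $-1$. This is \eqref{wkb}.
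\end{proof}

Finally we recall why every Schwartz initial condition generates a Schwartz solution. By \cite{dLG}, data with $L_1,L_2,\partial_xL\in H^\infty(\R)$ generate a unique maximal solution in the same class. Its lifespan $t_*$ can be finite only if $\int_0^{t_*}\|\partial_xL\|_{L^\infty}^2\dd t=\infty$.

The functional $\int(|\partial_x^2L|^2-\frac54|\partial_xL|^4)\,\dd x$ is conserved by the isotropic equation, where it is the NLS energy \cite{ZT}. Its derivative along \eqref{LL} therefore comes from the term $L\times JL$ alone, and is $\cO(1+\|\partial_x^2L\|_{L^2}^2)$. By \eqref{energy}, $\|\partial_xL\|_{L^4}^4\le C\|\partial_x^2L\|_{L^2}$. Gronwall's inequality now bounds $\|\partial_x^2L\|_{L^2}$ on finite time intervals, so the solution is global.

Suppose that $\langle x\rangle^{2j}e$ is integrable, locally uniformly in $t$. Interpolation with the Sobolev norms gives $\langle x\rangle^{j-1/2}\partial_tL\in L^2$. Integrating \eqref{energy} against truncations of $\langle x\rangle^{2j+1/2}$ then shows that $\langle x\rangle^{2j+1/2}e$ is integrable. By induction from $j=0$, and interpolation once more, the solution stays in the Schwartz class.

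\end{document}
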